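\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\e}{\varepsilon}
\newcommand{\JL}{\mathrm{JL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
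\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Epsilon dichotomy in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the epsilon dichotomy conjecture of Prasad and Takloo-Bighash over every non-archimedean local field, characteristic two included, for all inner forms of $\GL_n$ and all twisting characters. The result extends to inseparable quadratic extensions, for which distinction is decided by the standard root number. We also classify the distinguished generic representations. The proof rests on an exact functional equation for open intertwining periods. It needs no type theory and no prior uniqueness theorem for linear periods.
\end{abstract}

\maketitle

\section{Introduction}

Prasad and Takloo-Bighash \cite[Conjecture 1]{PTB} predicted that a root number decides whether a discrete series of an inner form of $\GL_n$ has a twisted linear period. Matringe \cite{Mat} recently completed the proof for $p$-adic fields and the trivial character. He showed that the distinction of a cuspidal representation can be read off a sign in the functional equation of an open intertwining period. In this paper we prove the conjecture over all non-archimedean local fields and for all characters. Characteristic two is allowed, although the period subgroup is then no longer defined by an involution. So are inseparable extensions, for which that subgroup is not even reductive.

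Let $F$ be a non-archimedean local field of any characteristic, $D$ a central division $F$-algebra of dimension $d^2$, and $\CM=\CM_m(D)$. Put $n=md$ and $G=G_m=\CM^\times$. Let $A$ be either $F\times F$ or a quadratic field extension of $F$, separable or not. We say that $A$ \emph{embeds} in $\CM$ if it does so in such a way that $D^m$ is a free $A$-module. This means that $m$ is even if $A=F\times F$, and that $n$ is even if $A$ is a field. Assume that this holds, and let $H$ be the centralizer of $A$ in $G$. Let $\chi$ be a unitary character of $A^\times$, viewed as a character of $H$ through the reduced norm over $A$, and put $\omega=\chi|_{F^\times}$. A representation $\pi$ of $G$ is \emph{distinguished} if $\Hom_H(\pi,\chi)\neq0$.

For an L-parameter $\phi$ put $\phi^*=\phi^\vee\otimes\omega$. We call $\phi$ \emph{$\omega$-symplectic} if it takes values in $\mathrm{GSp}_n(\C)$ with similitude character $\omega$. Let $\phi_A$ be the restriction of $\phi$ to the Weil--Deligne group of $A$, and $\psi_A$ a nontrivial character of $A$ which is trivial on $F$. We set
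\[\e_A(\phi):=\epsilon(1/2,\phi_A\otimes\chi^{-1},\psi_A),\]
which is a product of two factors when $A=F\times F$. If $\phi\simeq\phi^*$, this number does not depend on $\psi_A$.

\begin{theorem}\label{thm:main}
Let $\pi$ be a discrete series representation of $G$ with L-parameter $\phi_\pi$. Then $\dim\Hom_H(\pi,\chi)\leq1$, and $\pi$ is distinguished if and only if $\phi_\pi$ is $\omega$-symplectic and $\e_A(\phi_\pi)=(-1)^m$.
\end{theorem}

\begin{remark}\label{rem:cases}
When $A$ is a field, an unramified twist of $\pi$ reduces an arbitrary character $\chi$ to a unitary one, so nothing is lost by assuming $\chi$ unitary. The sign condition takes the following forms.
\begin{enumerate}
\item Let $A/F$ be a separable field extension with quadratic character $\eta$, and $\psi$ a nontrivial character of $F$. For $\omega$-symplectic $\phi$, inductivity of epsilon factors gives
\[\e_A(\phi)=\eta\omega(-1)^{n/2}\,\epsilon(1/2,\phi\otimes\mathrm{Ind}_A^F\chi^{-1},\psi),\]
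and we recover the usual statement of the conjecture.
\item If $A=F\times F$, then $\e_A(\phi)=1$ whenever $\phi\simeq\phi^*$.
\item If $A/F$ is inseparable, then $x\mapsto x^2$ is a field isomorphism $A\to F$, and $\chi(x)=\mu(x^2)$ for a character $\mu$ of $F^\times$. The criterion is that $\phi_\pi\otimes\mu^{-1}$ be symplectic with $\epsilon(1/2,\phi_\pi\otimes\mu^{-1},\psi)=(-1)^m$.
\end{enumerate}
\end{remark}

For $F$ of characteristic zero and $\chi=1$, the theorem is the outcome of \cite{Xue,Sec,SX,Mat} when $A$ is a field, and of \cite{BPW,ALMSY} when $A$ is split. Its cuspidal case is then \cite[Theorem 1.1]{Mat}. For general $\chi$, the conjecture was verified for Steinberg representations in \cite{Ch}, and for level zero cuspidal representations of the split group in \cite{ChM}. Over $p$-adic fields and for $d\leq2$, Xue and Yan \cite{XY} proved the direct implication, as well as the converse when $\omega=1$ and the base change of $\JL(\pi)$ is cuspidal. The archimedean case is settled in \cite{ST}. In positive characteristic we know of no earlier proof, even for $\chi=1$. Notes of Suzuki on this case are acknowledged in \cite{Mat}; we have not seen them. The inseparable case does not seem to have been considered before.

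The next statement gives the rest of the conjecture and extends \cite[Theorem 1.2]{Mat}. We call an irreducible representation \emph{generic} if it is parabolically induced from an essentially square-integrable one. This includes all representations with generic Jacquet--Langlands transfer.

\begin{theorem}\label{thm:generic}
Let $\pi$ be an irreducible representation of $G$.
\begin{enumerate}
\item If $\pi$ is distinguished, there is a decomposition into irreducible parameters
\[\phi_\pi=\bigoplus_{i\in I}\phi_i\oplus\bigoplus_{j\in J}(\phi_j\oplus\phi_j^*)\]
in which each $\phi_i$, $i\in I$, is $\omega$-symplectic and satisfies $\e_A(\phi_i)=(-1)^{\dim\phi_i/d}$. In particular $\phi_\pi$ is $\omega$-symplectic and $\e_A(\phi_\pi)=(-1)^m$.
\item If $\pi$ is generic and $\phi_\pi$ has such a decomposition, then $\pi$ is distinguished.
\end{enumerate}
\end{theorem}

Here is an outline of the proof. The plan is that of \cite{Mat}: we evaluate at $s=0$ the functional equation of the open intertwining period $J_\pi(s)$. The results on which \cite{Mat} relies, namely uniqueness of periods, the direct implication, the analysis of \cite{MOY} and a globalization theorem for self-dual representations, are not available in our setting. We proceed in three steps instead.

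First, Theorem \ref{thm:FE} gives the functional equation with its exact constant, for every discrete series $\pi$, self-dual or not. For $\chi=1$ in characteristic zero it was known up to a constant \cite{SX,MOY}, and the constant was found in \cite{Mat} for symplectic cuspidal $\pi$. We globalize $\pi$ on a division algebra. When $A$ is \'etale this can be done so that the global period is an integral over a compact space, as in Hecke's formula for toric periods of Eisenstein series.

Second, Proposition \ref{prop:pole} shows that a distinguished discrete series satisfies $\phi_\pi\simeq\phi_\pi^*$, and that under this condition $\dim\Hom_H(\pi,\chi)$ is the order of the pole of $J_\pi(s)$ at $0$. The proof is a short argument with a divided difference operator. Together with the first step it expresses the multiplicity in terms of $\e_A(\phi_\pi)$, the parity of $\phi_\pi$, and the Frobenius--Schur sign of $\pi$ (Theorem \ref{thm:sign}).

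Third, we determine this last sign in Section \ref{sec:proof}, extending a theorem of Prasad and Ramakrishnan \cite{PR}.

\section{Notation}\label{sec:not}

From now on $A$ is not assumed to embed in $\CM$. We put $r(\pi)=\dim\Hom_H(\pi,\chi)$ if it does, and $r(\pi)=0$ otherwise. Let $\varpi$ be a uniformizer of $F$ and $q=|\varpi|^{-1}$. Fix a nontrivial character $\psi$ of $F$ and an element $u\in A-F$, with $u^2=t_1u+t_0$ and $t_0,t_1\in F$. We take $\psi_A(xu+y)=\psi(x)$. Conjugation in $A$ is defined by $\bar u=t_1-u$, and is trivial if $A/F$ is inseparable. In all cases
\begin{equation}\label{eq:conj}
\psi_A(\bar x)=\psi_A(x)^{-1},\qquad \chi(x)\chi(\bar x)=\omega(N_{A/F}(x)).
\end{equation}
Spaces of matrices over $D$ carry the product of the measures self-dual for $\psi\circ\Trd$. Characters of $F^\times$ are viewed as characters of $G$ through $\Nrd$, and $\nu=|\Nrd|$. We write $\pi[s]=\nu^s\otimes\pi$ and $\pi^*=\pi^\vee\otimes\omega$. The central character of $\pi$ is $\omega_\pi$, and $e(\pi)$ is the real number for which $\pi[-e(\pi)]$ has unitary central character. Discrete series are unitary, and $\times$ denotes normalized parabolic induction. Local factors are those of Deligne and Langlands, taken with respect to $\psi$ unless another character is displayed.

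We use the following standard facts, which hold in every characteristic \cite{DKV,Tad,Bad02,BHLS}. An essentially square-integrable representation $\delta$ is the unique irreducible subrepresentation of a product
\begin{equation}\label{eq:segment}
\rho[a_1]\times\dots\times\rho[a_k],\qquad a_1>\dots>a_k,
\end{equation}
attached to a segment, with $\rho$ unitary and cuspidal. Its Jacquet module along a standard maximal parabolic subgroup is zero or $\delta'\otimes\delta''$, where $\delta'$ is attached to $a_1,\dots,a_i$ and $\delta''$ to $a_{i+1},\dots,a_k$. If two segments are unlinked, the product of the corresponding representations is irreducible and does not depend on their order. If $\rho$ is cuspidal, then $\JL(\rho)$ is a generalized Steinberg representation $\St_l(\sigma)$, where $\sigma$ is cuspidal on some $\GL_{n_0}(F)$ and $l$ is the least positive integer with $d\mid ln_0$.

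By \cite{HT,Hen,LRS}, the map $\delta\mapsto\phi_\delta:=\phi_{\JL(\delta)}$ is a bijection onto the irreducible $n$-dimensional representations of $W_F\times\mathrm{SL}_2(\C)$. The parameter of a product of such $\delta$, or of a Langlands quotient, is the sum of the parameters of the factors. The parameters of $\delta$ and of \eqref{eq:segment} have the same underlying semisimple Weil representation, and gamma factors depend only on the latter.

\section{Distinguished representations}

In this section $A$ embeds in $\CM$, so that $V=D^m$ is a module over the semisimple algebra $D\otimes A$. For a submodule $V'$ we denote its automorphism group by $H(V')$. Let $W$ be a $D$-subspace of $V$. Then $W_0=\{x\in W:ux\in W\}$ is the largest submodule contained in $W$. Let $X$ be a $D$-complement of $W_0$ in $W$. If $x,y\in X$ and $x+uy\in W_0$, then $y\in W_0$, so $x=y=0$. Hence
\begin{equation}\label{eq:orbit}
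V=W_0\oplus(X\oplus uX)\oplus Y,\qquad W=W_0\oplus X,
\end{equation}
for some submodule $Y$. The $H$-orbit of $W$ is therefore determined by $\dim W$ and the isomorphism class of $W_0$. The orbit with $W_0=0$ is open and those with $W_0=W$ are closed. If $A$ is split, let $k_0$ be $d$ times the difference of the dimensions of the two isotypic parts of $W_0$. If $A$ is a field, let $k_0=0$. Thus $k_0=0$ if and only if $W_0$ is free over $A$.

\begin{lemma}\label{lm:geom}
Let $\sigma$ be a smooth representation of $G_a\times G_{m-a}$. The representation of $G$ induced from $\sigma$ has a finite $H$-stable filtration indexed by the orbits of $a$-dimensional subspaces. Consider the step attached to \eqref{eq:orbit}, and the normalized Jacquet module of $\sigma$ on $\GL(W_0)\times\GL(X)\times\GL(X)\times\GL(Y)$. The $(H,\chi)$-coinvariants of the former are naturally the coinvariants of the latter for the group and character
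\[H(W_0)\times\GL(X)\times H(Y),\qquad(\chi\otimes\omega\otimes\chi)\,\vartheta,\]
where $\GL(X)$ is embedded diagonally. The character $\vartheta$ is trivial if $k_0=0$, and $\vartheta(z)=|z|^{-k_0^2/2}$ for $z\in F^\times\subset H(W_0)$.
\end{lemma}

\begin{proof}
The filtration is given by Mackey theory \cite{BZ}. The stabilizer of $W$ in $H$ is $S=(H(W_0)\times\GL(X)\times H(Y))\ltimes U$, where $U$ is the unipotent radical of the stabilizer in $H$ of the flag $W_0\subset AW$. The maps
\[\Hom_{D\otimes A}(AX,W_0)\to\Hom_D(X,W_0),\quad\Hom_{D\otimes A}(Y,AX)\to\Hom_D(Y,AX/X)\]
are bijective. So the image of $U$ in $\GL(W)\times\GL(V/W)$ is the unipotent group defining the Jacquet module. Frobenius reciprocity now gives the claim with $\vartheta=\delta_S\delta_Q^{-1/2}$, where $Q$ is the stabilizer in $G$ of $W_0\subset W\subset AW$.

The blocks involving $X$ contribute trivially to $\vartheta$. So does the block $\Hom(Y,W_0)$ if $W_0$, hence also $Y$, is free. Suppose that $A$ is split, and let $a_\pm$ and $y_\pm$ be $d$ times the dimensions of the isotypic parts of $W_0$ and $Y$. Since $a_++y_+=a_-+y_-$, the exponent of $|z|$ is
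\[a_+y_++a_-y_--\tfrac12(a_++a_-)(y_++y_-)=-\tfrac12(a_+-a_-)^2.\qedhere\]
\end{proof}

\begin{corollary}\label{cor:scalars}
Suppose that $\sigma=\delta\otimes\sigma_2$ with $\delta$ essentially square-integrable and $e(\delta)\geq0$, and that $W_0\neq0$. Then $\varpi\in H(W_0)$ acts on the Jacquet module, if it is nonzero, by a scalar $\lambda$. We have $\lambda\neq\chi\vartheta(\varpi)$ unless $W_0=W$, this module is free, and $e(\delta)=0$.
\end{corollary}

\begin{proof}
By Section \ref{sec:not} we have $|\lambda|\leq1$, with equality only if $W_0=W$ and $e(\delta)=0$. On the other hand $\vartheta(\varpi)\geq1$, with equality only if $W_0$ is free.
\end{proof}

For $p$-adic fields and $\chi=1$, the next result is due to Suzuki \cite{Suz} when $A$ is a field; see \cite{ALMSY} for split $A$.

\begin{proposition}\label{prop:standard}
Let $\delta_1,\dots,\delta_k$ be essentially square-integrable, with $e(\delta_1)\geq\dots\geq e(\delta_k)$. If $\delta_1\times\dots\times\delta_k$ is distinguished, then the $\delta_i$ can be partitioned into pairs $\{\delta,\delta^*\}$ and distinguished discrete series.
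\end{proposition}

\begin{proof}
We use induction on $k$. Let $b$ be the largest value of $|e(\rho)|$ for $\rho$ in the cuspidal support of the product. Among the $\delta_i$ whose support contains a $\rho$ with $|e(\rho)|=b$, choose one of least degree and call it $\delta$. The isomorphism $g\mapsto g^{-1}$ from $(\CM^{\mathrm{op}})^\times$ to $G$ preserves standard modules, replaces $\chi$ by $\chi^{-1}$, and changes the signs of all exponents. So we may assume that $e(\rho)=b$, and then $e(\delta)\geq0$. The segment of $\delta$ is not linked to that of any earlier factor. Hence the product is isomorphic to $\delta\times\sigma_2$, where $\sigma_2$ is the standard module formed by the other factors.

Some orbit in Lemma \ref{lm:geom} has nonzero coinvariants. If $W_0\neq0$, Corollary \ref{cor:scalars} shows that $\delta$ is a distinguished discrete series and that $\sigma_2$ is distinguished, and induction applies.

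Suppose that $W_0=0$. By \cite{BZ}, the Jacquet module of $\sigma_2$ is filtered by representations $(\prod\delta_i')\otimes(\prod\delta_i'')$, where $\delta_i'\otimes\delta_i''$ is a Jacquet module of $\delta_i$ and either factor may be empty. For one of them, $\delta^*$ is a quotient of $\prod\delta_i'$ and $\prod\delta_i''$ is distinguished. Then $\rho^*$ lies in the support of some $\delta_j'$. Its exponent $-b$ is minimal, so $\delta_j'=\delta_j$. By the choice of $\delta$, the degree of $\delta_j$ is at least that of $\delta$. Therefore $\delta_j\simeq\delta^*$ and the other $\delta_i'$ are empty. The product of the remaining factors is thus distinguished, and induction applies again.
\end{proof}

\section{Intertwining operators}

Put $n(X)=\sm1X01$. The standard intertwining operator $\sigma_1\times\sigma_2\to\sigma_2\times\sigma_1$ is the meromorphic continuation of
\[Mf(g)=\int f(wn(X)g)\,dX,\]
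followed by the exchange of the two tensor factors. Here $w$ is the block permutation matrix. We refer to \cite{Wal} for rationality and for the factorization of these operators. The sign in the next statement goes back to Olshanski \cite{Ols}.

\begin{proposition}\label{prop:M}
Let $\pi$ be a discrete series of $G$. The leading Laurent coefficient at $s=0$ of $M(s):\pi[s]\times\pi[-s]\to\pi[-s]\times\pi[s]$ is a positive multiple of $\omega_\pi(-1)\Id$.
\end{proposition}

\begin{proof}
The coefficient is a nonzero scalar because $\pi\times\pi$ is irreducible. Let $v\in\pi$ be a unit vector and $\Phi$ the characteristic function of a lattice in $\CM$. Let $f_s$ be the section supported on the big cell through the identity with $f_s\sm10Y1=\Phi(Y)\,v\otimes v$. Since $wn(X)=\sm{-X^{-1}}10X\sm10{X^{-1}}1$, we get
\[\langle M(s)f_s(1),v\otimes v\rangle=\omega_\pi(-1)\int_G\Phi(X^{-1})\,|\langle\pi(X)v,v\rangle|^2\,\nu(X)^{-2s-n}dX.\]
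The integral converges for $\re s>0$ by square-integrability, and it is positive for real $s>0$.
\end{proof}

\section{Open intertwining periods}\label{sec:OIP}

In Sections \ref{ss:def} and \ref{ss:ps} we also allow $F=\C$, in which case only principal series are considered.

\subsection{The functional equation}\label{ss:def}

Let $G'=\GL_2(\CM)=G_{2m}$, and let $P$ be its upper triangular parabolic subgroup. We identify $\CM_A=\CM\otimes A$ with the space of rows $\CM^2$ by $xu+y\mapsto(x,y)$. Right multiplication embeds $H'=\CM_A^\times$ in $G'$:
\begin{equation}\label{eq:embed}
xu+y\longmapsto\begin{pmatrix}t_1x+y&t_0x\\x&y\end{pmatrix}.
\end{equation}
Thus $A$ embeds in $\CM_{2m}(D)$ with centralizer $H'$. The orbit $PH'$ is the open one, and $P\cap H'$ is the diagonal copy of $G$. Fix a maximal compact subgroup $K'$ with $G'=PK'$. If $F=\C$, we take the unitary group of $\C^n\otimes A$ for the standard hermitian forms on $\C^n$ and on $A=\C^2$. Sections are $K'$-finite, and a section is called flat if its restriction to $K'$ is independent of $s$. Put $\hgt(\sm a*0bk)=\nu(ab^{-1})$ for $k\in K'$.

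Let $\pi$ have finite length, and let $\ell:\pi\otimes\pi^*\to\C$ be the canonical pairing. For a flat section $f_s$ of $I_\pi(s)=\pi[s]\times\pi^*[-s]$ we set
\[J_\pi(s,f)=\int_{G\backslash H'}\ell(f_s(h))\chi(h)^{-1}dh.\]
We identify $\pi^{**}$ with $\pi$, and write $M_\pi(s):I_\pi(s)\to I_{\pi^*}(-s)$ for the intertwining operator. The rationality argument below is that of Blanc and Delorme \cite{BD}; see \cite{CM} for symmetric pairs in odd characteristic.

\begin{lemma}\label{lm:rational}
For $\re s\gg0$ the integral converges absolutely and $J_\pi(s)\neq0$. If $F$ is non-archimedean, there is a nonzero $R\in\C[q^{\pm s}]$ such that $R(s)J_\pi(s,f)\in\C[q^{\pm s}]$ for all flat sections $f$.
\end{lemma}

\begin{proof}
Write $h\in H'$ as $pk$ with $p=\sm a*0b$. The lower left block of $p^{-1}up=kuk^{-1}$ is $b^{-1}a$, so $b^{-1}a$ stays in a bounded subset of $\CM$. On such a set, matrix coefficients of $\pi$ are bounded by a multiple of a negative power of $\nu$. The integrand is thus dominated by $\hgt(h)^t$, where $t-\re s$ is constant. Let $\Phi\geq0$ be a Schwartz function on $\CM_A$ with $\Phi(0)>0$. Then $\hgt(g)^t$ is dominated by $\nu(g)^t\int_G\Phi((0,y)g)\nu(y)^{2t}d^\times y$. The integral of this function over $G\backslash H'$ is $\int_{H'}\Phi(h)\nu(h)^tdh$, which is finite for large $t$. Sections supported in $PH'$ show that $J_\pi(s)\neq0$, by density if $F=\C$.

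Now apply Lemma \ref{lm:geom} to $(G',H')$ and to the module of sections with coefficients in $\C[q^{\pm s}]$. If $W_0\neq0$, then $\varpi\in H(W_0)$ acts on the Jacquet module by a positive power of $q^{-s}$ times an operator which is independent of $s$ and has a minimal polynomial. So the coinvariants of every non-open step are killed by a nonzero element of $\C[q^{\pm s}]$. Let $R$ be the product of these elements. In the coinvariants, $Rf$ equals a section supported in $PH'$, and the period of such a section lies in $\C[q^{\pm s}]$.
\end{proof}

For a parameter $\phi$ of dimension $n=md$, put $\Lambda_\phi=\wedge^2\phi\otimes\omega^{-1}$ and $S_\phi=\mathrm{Sym}^2\phi\otimes\omega^{-1}$, and set
\[\alpha(s,\phi)=(-1)^{n-m}\det\phi(-1)\;\gamma(s+\tfrac12,\phi_A\otimes\chi^{-1},\psi_A)\,\frac{\gamma(2s+1,\Lambda_\phi)}{\gamma(2s,S_\phi)}.\]

\begin{theorem}\label{thm:FE}
If $\pi$ is essentially square-integrable, then
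\begin{equation}\label{eq:FE}
J_{\pi^*}(-s)\circ M_\pi(s)=\alpha(s,\phi_\pi)\,J_\pi(s).
\end{equation}
\end{theorem}

The proof occupies the rest of this section. We begin with four observations.

(a) Put $j(s,\phi_1,\phi_2)=\gamma(2s+1,\phi_1\otimes\phi_2\otimes\omega^{-1})/\gamma(2s,\phi_1\otimes\phi_2\otimes\omega^{-1})$. Then
\begin{align}
\alpha(s,\phi_1\oplus\phi_2)&=\alpha(s,\phi_1)\,\alpha(s,\phi_2)\,j(s,\phi_1,\phi_2),\label{eq:sum}\\
\alpha(s,\phi)\,\alpha(-s,\phi^*)&=j(s,\phi,\phi).\label{eq:twice}
\end{align}
The first identity is clear. The second follows from \eqref{eq:conj} and the relation $\gamma(s,\tau)\gamma(1-s,\tau^\vee)=\det\tau(-1)$.

(b) Equation \eqref{eq:FE} passes from $\pi$ to any subrepresentation $\pi_0$, with the same factor. Indeed, a section of $I_{\pi_0}(s)$ lifts to $\pi_0[s]\times\pi^*[-s]\subset I_\pi(s)$, compatibly with $J$ and $M$.

(c) The validity of \eqref{eq:FE} does not depend on $\psi$ and $u$. Replacing $\psi$ by $\psi(a\,\cdot)$ multiplies both $M_\pi$ and $\alpha$ by $|a|^{n^2/2}$. Replacing $u$ by $au+b$ conjugates $H'$ by $\sm ab01$. This multiplies the proportionality factor in \eqref{eq:FE} by $\omega^n\omega_\pi^{-2}(a)|a|^{-2ns}$, and the change of $\psi_A$ into $\psi_A(a^{-1}\cdot)$ has the same effect on $\alpha$.

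(d) It suffices to treat $\chi$ of finite order. Indeed, the proof of Lemma \ref{lm:rational} applies when an unramified twist of $\chi$ is added to the variables, and the resulting $R$ is nonzero at each such twist. Both sides of \eqref{eq:FE} are therefore rational in the twist, and the twists of finite order are dense among the unitary ones.

\subsection{Characters and principal series}\label{ss:ps}

\begin{lemma}\label{lm:char}
Equation \eqref{eq:FE} holds if $m=1$ and $\pi=\mu\circ\Nrd$.
\end{lemma}

\begin{proof}
Let $\mu_s=\mu|\cdot|^s$, and let $\xi=(\mu_s\circ N_{A/F})\chi^{-1}$, viewed as a character of $H'$. Its restriction to $G$ is $\zeta=\mu_s^2\omega^{-1}$. For a Schwartz function $\Phi$ on $\CM_A=D^2$, put
\[f_\Phi(g)=\mu_s(g)\nu(g)^{n/2}\int_G\Phi((0,y)g)\,\zeta(y)\nu(y)^n\,d^\times y.\]
Since $D$ is a division algebra, every flat section is of this form up to a nonzero meromorphic factor. For $\re s\gg0$,
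\[J_\pi(s,f_\Phi)=\int_{H'}\Phi(h)\xi(h)\nu(h)^{n/2}dh=:Z(\Phi,\xi).\]
This is a Godement--Jacquet integral on $\CM_A$ at the point $1/2$.

Let $\widehat\Phi$ be the Fourier transform of $\Phi$ for $\psi_A\circ\Trd$. Its restriction to $D$ is the Fourier transform of $\varphi(y)=\int_D\Phi(y,X)dX$ for $\psi\circ\Trd$. As $(0,y)wn(X)=(y,yX)$, we have $M_\pi(s)f_\Phi(1)=\mu(-1)^n\int_G\varphi(y)\zeta(y)d^\times y$. We apply the functional equation of \cite{GJ} on $D$, and then translate $\Phi$ by $h\in H'$. For $\re s\ll0$ this gives
\[M_\pi(s)f_\Phi(h)=\frac{\mu(-1)^n}{\gamma_D(\frac{1-n}2,\zeta)}\,\mu_s(h)\nu(h)^{-n/2}\int_G\widehat\Phi(h^{-1}y)\,\zeta(y)^{-1}\nu(y)^n\,d^\times y,\]
where $\gamma_D$ is the Godement--Jacquet factor. Integrating over $G\backslash H'$ and using the functional equation on $\CM_A$, we find
\[J_{\pi^*}(-s,M_\pi(s)f_\Phi)=\frac{\mu(-1)^nZ(\widehat\Phi,\xi^{-1})}{\gamma_D(\frac{1-n}2,\zeta)}=\frac{\mu(-1)^n\gamma_{\CM_A}(\frac12,\xi,\psi_A)}{\gamma_D(\frac{1-n}2,\zeta)}\,J_\pi(s,f_\Phi).\]

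On an inner form of $\GL_n$ of split rank $m'$, the Godement--Jacquet factor of a character is $(-1)^{n-m'}$ times the gamma factor of its parameter. This sign is $(-1)^{n-1}$ for $D$. It is $1$ for $\CM_A$, because either $A$ is split and the sign occurs twice, or $A$ is a field and $m'=\gcd(2,n)$. Finally, $\phi_\pi$ has the same gamma factors as $\bigoplus_{i=1}^n\mu|\cdot|^{i-(n+1)/2}$. After cancellation,
\[\frac{\gamma(2s,S_{\phi_\pi})}{\gamma(2s+1,\Lambda_{\phi_\pi})}=\prod_{i=0}^{n-1}\gamma(-i,\zeta)=(-1)^{n-1}\gamma_D(\tfrac{1-n}2,\zeta).\qedhere\]
\end{proof}

The next argument is modelled on \cite{JLR,Mat21}.

\begin{lemma}\label{lm:mult}
Suppose that $\pi_1$ and $\pi_2$ satisfy \eqref{eq:FE}, and that the composite
\[\pi_1[s]\times\pi_2^*[-s]\to\pi_2^*[-s]\times\pi_1[s]\to\pi_1[s]\times\pi_2^*[-s]\]
is the scalar $j(s,\phi_{\pi_1},\phi_{\pi_2})$. Then $\pi=\pi_1\times\pi_2$ satisfies \eqref{eq:FE}.
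\end{lemma}

\begin{proof}
Let $Q=LU$ be the parabolic subgroup of $G$ defining $\pi$, and $Q_A=L_AU_A$ the corresponding subgroup of $H'$. We view $I_\pi(s)$ as $\pi_1[s]\times\pi_2[s]\times\pi_1^*[-s]\times\pi_2^*[-s]$. Let $M_{ij}$ be the operator exchanging the factors in positions $i$ and $j$, and $w_{ij}$ its permutation matrix. The pairing $\ell$ is the integral of $\ell_1\otimes\ell_2$ against $\omega^{-1}$ over $Q\backslash G$. Hence
\[J_\pi(s,f)=\int_{Q\backslash H'}(\ell_1\otimes\ell_2)(f_s(h))\chi(h)^{-1}dh,\]
and this converges absolutely for $\re s\gg0$ by the estimate in Lemma \ref{lm:rational}.

We integrate successively over $U\backslash U_A$, $L\backslash L_A$ and $Q_A\backslash H'$. By \eqref{eq:embed}, the element $\sm1{Xu}01$ of $U_A$ is an upper unipotent matrix times the elementary matrix with $X$ in the block $(3,2)$. So the first integral is $M_{23}f_s(w_{23}^{-1}h)$. With measures independent of the $\pi_i$, we obtain
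\begin{equation}\label{eq:mult}
J_\pi(s,f)=\int_{Q_A\backslash H'}\bigl(J_{\pi_1}(s)\otimes J_{\pi_2}(s)\bigr)\bigl(M_{23}f_s(w_{23}^{-1}h)\bigr)\chi(h)^{-1}dh,
\end{equation}
where $M_{23}f_s$ is viewed in $I_{\pi_1}(s)\times I_{\pi_2}(s)$. The space $Q_A\backslash H'$ is compact, so this also gives the meromorphic continuation when $F=\C$.

Now $M_\pi(s)=M_{23}M_{12}M_{34}M_{23}$. Insert this in \eqref{eq:mult} for $\pi^*$. The two adjacent operators $M_{23}$ give the factor $j(s,\phi_{\pi_1},\phi_{\pi_2})$, and $M_{12}M_{34}$ gives $\alpha(s,\phi_{\pi_1})\alpha(s,\phi_{\pi_2})$. We conclude by \eqref{eq:sum}.
\end{proof}

\begin{corollary}\label{cor:ps}
Equation \eqref{eq:FE} holds for every principal series $\pi$ of $\GL_n(F)$. Suppose moreover that $\pi$, $\chi$ and $\psi$ are unramified, that $O_F[u]$ is the maximal order of $A$, and that the groups of integral points have volume one. If $f^0$ is the spherical section with $\ell(f^0(1))=1$, then
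\[J_\pi(s,f^0)=\frac{L(s+\frac12,\phi_A\otimes\chi^{-1})\,L(2s,\Lambda_\phi)}{L(2s+1,S_\phi)},\qquad\phi=\phi_\pi.\]
\end{corollary}

\begin{proof}
For two characters of $F^\times$, the hypothesis on the composite in Lemma \ref{lm:mult} is the classical formula for $\GL_2$. It extends to principal series by factorization. So the first claim follows from Lemma \ref{lm:char} by induction. For the second, when $n=1$, take for $\Phi$ the characteristic function of $O_F[u]$ in the proof of Lemma \ref{lm:char}. The general case follows from \eqref{eq:mult} and the Gindikin--Karpelevich formula for $M_{23}f^0$.
\end{proof}

\subsection{The global argument}

We use the global Jacquet--Langlands correspondence for a central division algebra $\fB$ of index $n$ over a global field without real places. It is proved in \cite{Bad08} for number fields and in \cite{BR} for function fields. It states that the automorphic representations $\Pi$ of $\fB_\A^\times$ occur with multiplicity one, and correspond bijectively to the discrete automorphic representations $\JL(\Pi)$ of $\GL_n(\A)$ whose local characters all have nonzero transfer to $\fB_v^\times$. This transfer is the character of $\Pi_v$ up to sign.

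\begin{lemma}\label{lm:glob}
Let $n\geq2$, let $\pi$ be cuspidal, and let $\chi$ have finite order. There exist a global field $\fF$ without real places, a quadratic field extension $\fE$, a finite order Hecke character $\Xi$ of $\fE$ with restriction $\Omega$ to $\A^\times=\A_\fF^\times$, a central division $\fF$-algebra $\fB$, and a unitary automorphic representation $\Pi$ of $\fB_\A^\times$, such that:
\begin{enumerate}
\item at some place $v_0$ these data give $F$, $A$, $\chi$, $\CM$ and an unramified twist of $\pi$;
\item at every other place, either $\fB_v$ is a division algebra and $\Pi_v$ is an unramified character, or $\fB_v$ is split and $\Pi_v$ embeds in a principal series;
\item $\JL(\Pi)$ is cuspidal, and $\omega_\Pi^2\neq\Omega^n$ on the units at some finite place $v_1$;
\item $\fB\otimes\fE$ is a division algebra if $A$ is \'etale.
\end{enumerate}
\end{lemma}

\begin{proof}
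Choose $\fE/\fF$ with completion $A/F$ at $v_0$. We take it separable if $A$ is \'etale, and $\fE=\fF^{1/2}$ otherwise. The character $\Xi$ exists by \cite[Chapter X, Theorem 5]{AT}. Write the invariant of $\CM$ as $h/n$ with $1\leq h\leq n$. Let $\fB$ have invariant $h/n$ at $v_0$, invariant $-1/n$ at $h$ other finite places, and be split elsewhere. If $\fE$ is separable we take these $h$ places split in $\fE$, which gives (4).

We prescribe a Bernstein block at finitely many places. At $v_0$ it is the block of $\pi$, and at the other non-split places it is the block of the trivial representation. At one split finite place $v_1$ it is the block of some $\mu_1\times\dots\times\mu_n$, where the $\mu_i$ are pairwise distinct on the units and $\prod\mu_i^2\neq\Omega_{v_1}^n$ on the units. Take a test function $f=\otimes f_v$ with $f(1)\neq0$, such that $f_v$ lies in the ideal of the prescribed block at these places, and is the characteristic function of $\GL_n(O_v)$ at the other finite places.

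Only finitely many $\gamma\in\fB^\times-\{1\}$ lie in the support of $f$. Choose a further finite place $v_2$ at which all the elements $\Nrd(\gamma-1)$ are units, and replace $f_{v_2}$ by the characteristic function of the pro-$p$ Iwahori subgroup. For a central idele $z$ of large norm, the support of $f$ now meets the cocompact lattice $\fB^\times z^{\mathbb Z}$ only in $1$. The kernel of $f$ on $L^2(\fB^\times z^{\mathbb Z}\backslash\fB_\A^\times)$ is thus nonzero at $(1,1)$, so $\Pi(f)\neq0$ for some irreducible constituent $\Pi$. This gives (1) and (2). By \cite{MW89}, every inertial class in the cuspidal support of a local component of a residual representation is repeated. Hence the choice at $v_1$ gives (3).
\end{proof}

Since $\JL(\Pi)$ is cuspidal, each $\JL(\Pi)_v$ is generic and has the same parameter $\phi_v$ as $\Pi_v$. At complex places and at unramified places it is a full principal series. Choose $u\in\fE-\fF$ and a nontrivial character of $\fF\backslash\A$, and define $G$, $H'$ and $G'$ over $\fF$ from $\fB$. We realize $\Pi^*$ on the functions $\Omega\bar\varphi$ with $\varphi\in\Pi$, and put $\ell(\varphi\otimes\varphi')=\int\varphi\varphi'\Omega^{-1}$, the integral being over $\A^\times G(\fF)\backslash G(\A)$. For a factorizable flat section $f_s$ of $\Pi[s]\times\Pi^*[-s]$ and $\re s\gg0$, set
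\[J_\Pi(s,f)=\int_{G(\A)\backslash H'(\A)}\ell(f_s(h))\,\Xi(h)^{-1}dh=\prod_vJ_{\Pi_v}(s,f_v).\]

\begin{lemma}\label{lm:globalFE}
The periods $J_\Pi$ and $J_{\Pi^*}$ extend meromorphically, and they satisfy $J_{\Pi^*}(-s,M_\Pi(s)f)=J_\Pi(s,f)$.
\end{lemma}

\begin{proof}
The Eisenstein series $E(f_s)$ on $G'(\A)$ is meromorphic in $s$ and satisfies $E(M_\Pi(s)f_s)=E(f_s)$ \cite[IV.1]{MW95}. Put $[H']=\A^\times H'(\fF)\backslash H'(\A)$.

Suppose that $\fB\otimes\fE$ is a division algebra. Then $[H']$ is compact, and $H'(\fF)$ acts transitively on the $\fB$-lines in $\fB\otimes\fE$, so $G'(\fF)=P(\fF)H'(\fF)$. Unfolding gives $\int_{[H']}E(f_s)\Xi^{-1}=J_\Pi(s,f)$, and the lemma follows.

Otherwise $\fF$ is a function field, and we truncate as in \cite{JLR}. The group $G'$ has semisimple rank one. Let $t$ be large in terms of the level of $f$. Then $E(f_s)$ equals its constant term $E_P=f_s+M_\Pi(s)f_s$ wherever $\hgt>t$ \cite[I.2.7]{MW95}. By reduction theory, the function
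\[E^t(g)=E(f_s)(g)-\sum_{\gamma\in P(\fF)\backslash G'(\fF)}(E_P\,\mathbf 1_{\hgt>t})(\gamma g)\]
is supported in a set which is compact modulo $\A^\times G'(\fF)$ and independent of $s$. As $[H']$ has finite volume, $\int_{[H']}E^t\,\Xi^{-1}$ is meromorphic and satisfies the functional equation. We show that it equals $J_\Pi(s,f)$ for $\re s\gg0$. In that range $E^t$ is the sum over $P(\fF)\backslash G'(\fF)$ of
\[f_s\mathbf 1_{\hgt\leq t}-M_\Pi(s)f_s\,\mathbf 1_{\hgt>t}.\]
By \eqref{eq:orbit} there are two $H'(\fF)$-orbits. The proof of Lemma \ref{lm:rational} shows that $\hgt$ is bounded on $H'(\A)$, so for large $t$ the open orbit contributes $J_\Pi(s,f)$. The stabilizer of the closed orbit is a parabolic subgroup of $H'$ with Levi factor $H\times H$ and modulus $\delta_P^{1/2}$. By the Iwasawa decomposition, its contribution is dominated by $\sum_{x\leq t}x^{\re s}+\sum_{x>t}x^{-\re s}$, where $x$ runs over the values of $\hgt$. So it converges absolutely. The central units at $v_1$ of the first factor $H$ act on the two integrands by $(\omega_\Pi\Omega^{-n/2})^{\pm1}$. This character is nontrivial by Lemma \ref{lm:glob}(3), so the contribution vanishes. The same argument applies to $\Pi^*$.
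\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FE}]
Suppose first that $\pi$ is cuspidal. By Lemma \ref{lm:char} and observations (c) and (d), we may use the above global data. Let $T$ be a sufficiently large finite set of places. For each of the three families $\tau_v=(\phi_v)_{\fE_v}\otimes\Xi_v^{-1}$, $\Lambda_{\phi_v}$ and $S_{\phi_v}$ we have
\begin{equation}\label{eq:LFE}
L^T(s,\tau)=L^T(1-s,\tau^\vee)\prod_{v\in T}\gamma(s,\tau_v).
\end{equation}
For the first family the additive characters are the $\psi_{\fE_v}$, whose product is trivial on $\fE$. Over a function field, \eqref{eq:LFE} follows from the global Langlands correspondence \cite{Laf}, which is compatible with the local one at every place, and from \cite[\S9]{Del}. Over a number field it follows from \cite{Sha}. There the first family is the Rankin--Selberg product with a dihedral representation of $\GL_2$, and for the other two Shahidi's local factors agree with the Deligne--Langlands factors by \cite{She}.

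We expand Lemma \ref{lm:globalFE} outside $T$ by Corollary \ref{cor:ps} and the Gindikin--Karpelevich formula. With $\tau$ the first family, the quotient of $\prod_{v\in T}J_{\Pi_v^*}(-s,M_{\Pi_v}(s)f_v)$ by $\prod_{v\in T}J_{\Pi_v}(s,f_v)$ is
\[\frac{L^T(s+\frac12,\tau)}{L^T(\frac12-s,\tau^\vee)}\cdot\frac{L^T(2s+1,\Lambda)}{L^T(-2s,\Lambda^\vee)}\cdot\frac{L^T(1-2s,S^\vee)}{L^T(2s,S)}.\]
This equals $\prod_{v\in T}\alpha(s,\phi_v)$ by \eqref{eq:LFE}, because the signs in the factors $\alpha$ multiply to one. Indeed $\omega_\Pi(-1)=1$, and $(-1)^{n-m+h(n-1)}=1$ since $m=\gcd(h,n)$. At each $v\neq v_0$, equation \eqref{eq:FE} holds by Lemma \ref{lm:char}, Corollary \ref{cor:ps} and (b). Choosing $f_v$ with nonzero period at these places, we obtain \eqref{eq:FE} for $\Pi_{v_0}$. A shift in $s$ gives it for $\pi$.

In general $\pi$ embeds in a product \eqref{eq:segment}. The operator $M_{\rho^*}(-s)M_\rho(s)$ is a scalar by generic irreducibility. Applying \eqref{eq:FE} twice and using \eqref{eq:twice}, we see that this scalar is $j(s,\phi_\rho,\phi_\rho)$. By twisting and factorization, the hypothesis of Lemma \ref{lm:mult} holds for products of unramified twists of $\rho$. So \eqref{eq:segment} satisfies \eqref{eq:FE}, and so does $\pi$ by (b).
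\end{proof}

\section{The sign in the functional equation}

We first relate distinction to the pole of $J_\pi(s)$. For cuspidal $\pi$ and $\chi=1$ in characteristic zero this relation is recalled in \cite[Section 6]{Mat}, and multiplicity one was known in many cases, see for instance \cite{BM,ALMSY}. The idea of studying coinvariants as a module over a ring of parameters appears in \cite{BP}.

\begin{proposition}\label{prop:pole}
Let $\pi$ be a discrete series. If $\pi\not\simeq\pi^*$, then $r(\pi)=0$. If $\pi\simeq\pi^*$, then $r(\pi)\leq1$, and $s^{r(\pi)}J_\pi(s)$ is holomorphic and nonzero at $s=0$.
\end{proposition}

\begin{proof}
Put $\CO=\C[[s]]$. Let $\mathbf I$ be the space of flat sections of $\pi[s]\times\pi[-s]$ tensored with $\CO$, which is a smooth $\CO$-linear representation of $G'$. Let $\CN$ be its module of $(H',\chi)$-coinvariants, and $\CN^\circ\subset\CN$ the image of the sections supported in $PH'$. We apply Lemma \ref{lm:geom} to $(G',H')$.

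The open orbit contributes $0$ if $\pi\not\simeq\pi^*$, and $\CO$ otherwise. In the second case $J_\pi$ defines an $\CO$-linear map $\CN\to\C((s))$ which sends $\CN^\circ$ isomorphically onto $\CO$. In both cases $\CN^\circ$ is torsion free.

The contribution of any other orbit is killed by an element $\lambda q^{-as}-\chi\vartheta(\varpi)$ with $a>0$. By Corollary \ref{cor:scalars} this is a unit of $\CO$, except possibly for the closed orbit on which $W=W_0$ is free. That orbit exists exactly when $A$ embeds in $\CM$. For it the element is a unit or a uniformizer, so the contribution can be computed modulo $s$. It is the tensor square of the space of $(H,\chi)$-coinvariants of $\pi$. Hence
\begin{equation}\label{eq:N}
s\CN\subset\CN^\circ,\qquad\dim_\C\CN/\CN^\circ=r(\pi)^2.
\end{equation}

By Proposition \ref{prop:M}, some scalar multiple $N(s)$ of $M(s)$ is holomorphic at $0$ with $N(0)=\Id$. So the divided difference
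\[(\partial f)(s)=\frac{f(s)-N(-s)f(-s)}{2s}\]
defines a $\C$-linear, $G'$-equivariant endomorphism of $\mathbf I$. It satisfies $\partial(sf)+s\,\partial f=f$, and it descends to $\CN$. If $x\in\CN$ and $sx=0$, then $x=s\,\partial x$ lies in $\CN^\circ$, so $x=0$. Thus multiplication by $s$ embeds $\CN$ in $\CN^\circ$.

If $\pi\not\simeq\pi^*$ this gives $\CN=0$. Otherwise $J_\pi$ maps $\CN$ isomorphically onto $\CO$ or onto $s^{-1}\CO$. In both cases we conclude by \eqref{eq:N}.
\end{proof}

\begin{definition}
Let $\pi\simeq\pi^*$ be irreducible and unitary. Up to a scalar there is a unique nonzero bilinear form $\ell$ on $\pi$ with $\ell(\pi(g)v,\pi(g)v')=\omega(g)\ell(v,v')$. Define $c(\pi)=\pm1$ by $\ell(v',v)=c(\pi)\ell(v,v')$, and put
\[\kappa(\pi)=\omega(-1)^{n(n-1)/2}c(\pi).\]
For an irreducible parameter $\phi\simeq\phi^*$, put $b(\phi)=-1$ if $\phi$ is $\omega$-symplectic, and $b(\phi)=1$ otherwise.
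\end{definition}

These signs depend on $(A,\chi)$ only through $\omega$.

\begin{theorem}\label{thm:sign}
Let $\pi\simeq\pi^*$ be a discrete series with parameter $\phi$. Then
\begin{equation}\label{eq:sign}
(-1)^{r(\pi)}=(-1)^{n-m}\,\kappa(\pi)\,b(\phi)\,\e_A(\phi).
\end{equation}
\end{theorem}

\begin{proof}
Identify $\pi^*$ with $\pi$. Then $J_{\pi^*}=c(\pi)J_\pi$, because the two periods use the form $\ell$ in opposite orders. Put $N(s)=\gamma(2s,\phi\otimes\phi^\vee)M_\pi(s)$. By \eqref{eq:FE} and \eqref{eq:twice} we have $N(-s)N(s)=\Id$. With Proposition \ref{prop:M}, this shows that $N(s)$ is holomorphic at $0$ and that $N(0)=\pm\Id$. The leading coefficient of $\gamma(2s,\phi\otimes\phi^\vee)$ at $0$ is a positive multiple of $\epsilon(1/2,\phi\otimes\phi^\vee,\psi)$. This root number equals $\det\phi(-1)^{n-1}$ over any non-archimedean local field \cite{BH}. So $N(0)=\omega_\pi(-1)^n\Id$ by Proposition \ref{prop:M}.

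As $\phi\otimes\phi^\vee=\Lambda_\phi\oplus S_\phi$ and $\Lambda_\phi$ is self-dual, equation \eqref{eq:FE} becomes $c(\pi)J_\pi(-s)\circ N(s)=\beta(s)J_\pi(s)$, with
\[\beta(s)=(-1)^{n-m}\omega_\pi(-1)\det\Lambda_\phi(-1)\,\gamma(s+\tfrac12,\phi_A\otimes\chi^{-1},\psi_A)\,\frac{\gamma(2s,\Lambda_\phi)}{\gamma(-2s,\Lambda_\phi)}.\]
The parameter $\phi$ is tempered. Hence $\gamma(s,\Lambda_\phi)$ has a simple zero at $0$ if $\phi$ is $\omega$-symplectic, and is finite and nonzero there otherwise. The last quotient therefore tends to $b(\phi)$. The parameter $\phi_A\otimes\chi^{-1}$ is conjugate to its dual, so its gamma factor at $1/2$ is $\e_A(\phi)$. Finally $\det\Lambda_\phi=\omega_\pi^{n-1}\omega^{-n(n-1)/2}$. Thus
\[\beta(0)=(-1)^{n-m}\omega_\pi(-1)^n\omega(-1)^{n(n-1)/2}\,b(\phi)\,\e_A(\phi).\]
Multiply the functional equation by $s^{r(\pi)}$ and let $s$ tend to $0$. By Proposition \ref{prop:pole} we get $c(\pi)(-1)^{r(\pi)}\omega_\pi(-1)^n=\beta(0)$, which is \eqref{eq:sign}.
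\end{proof}

\begin{corollary}\label{cor:odd}
If moreover $m$ is odd, then $\kappa(\pi)=(-1)^{n-1}b(\phi)$.
\end{corollary}

\begin{proof}
Apply \eqref{eq:sign} with $A=F\times F$ and $\chi=(\omega,1)$. This algebra does not embed in $\CM$, and $\e_A(\phi)=1$.
\end{proof}

\section{Proof of the epsilon dichotomy conjecture}\label{sec:proof}

\subsection{The Frobenius--Schur sign}

In the next lemma $F=\C$ is allowed in (1) and (3). The argument for (1) is Prasad's \cite{Pra}.

\begin{lemma}\label{lm:kappa}
Let $\pi$ be irreducible and unitary.
\begin{enumerate}
\item If $D=F$, $\pi\simeq\pi^*$ and $\pi$ has a Whittaker model, then $\kappa(\pi)=1$.
\item If $\pi$ is a distinguished discrete series, then $\kappa(\pi)=1$.
\item Let $\sigma\simeq\sigma^*$ be irreducible and unitary, and let $a_1,\dots,a_k$ be real. If $\pi$ is the unique irreducible subrepresentation, or the unique irreducible quotient, of $\sigma[a_1]\times\dots\times\sigma[a_k]$, then $\pi\simeq\pi^*$ and $\kappa(\pi)=\kappa(\sigma)^k$.
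\end{enumerate}
\end{lemma}

\begin{proof}
Write $\ell(v,v')=\langle v,\Theta v'\rangle$. In this way the nonzero forms $\ell$ correspond to the nonzero antilinear maps $\Theta$ with $\Theta\pi(g)=\omega(g)^{-1}\pi(g)\Theta$. The scalar $\Theta^2$ has sign $c(\pi)$, because $\langle\Theta v,\Theta v\rangle=c(\pi)\langle v,\Theta^2v\rangle$.

Suppose that $g\in G$ and a linear form $\lambda\neq0$ satisfy $\overline{\lambda(\pi(g)\Theta v)}=z\lambda(v)$ for a scalar $z$. Applying this twice gives
\begin{equation}\label{eq:positive}
\omega(g)^{-1}\,\Theta^2\,\lambda\circ\pi(g^2)=|z|^2\lambda.
\end{equation}
For (1), take the Whittaker functional $\lambda$, which is unique up to a scalar, and $g=\diag(1,-1,1,\dots)$. Then $g^2=1$ and $\det g=(-1)^{n(n-1)/2}$.

For (2), Proposition \ref{prop:pole} shows that $\pi\simeq\pi^*$ and that $\Hom_H(\pi,\chi)$ is a line $\C\lambda$. Take $g$ with $gxg^{-1}=\bar x$ for $x\in A$, and $g=1$ if $A$ is inseparable. By \eqref{eq:conj} the form $\overline{\lambda\circ\pi(g)\Theta}$ is again $\chi$-equivariant, so \eqref{eq:positive} applies. The element $g^2$ lies in $H$, and its reduced norm over $A$ is $(-1)^{n/2}\Nrd(g)$. For \'etale $A$ one sees this over a splitting field, where $g$ is block antidiagonal. Hence $c(\pi)=\omega(-1)^{n/2}$, and $\kappa(\pi)=1$ since $n$ is even.

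For (3), the formula $(\Theta f)(g)=\omega(g)\Theta_\sigma^{\otimes k}(f(g))$ defines an antilinear map of the required kind on the induced representation. It induces one on $\pi$, so $c(\pi)=c(\sigma)^k$. If $\phi_\sigma$ has dimension $n_0$, then $\omega(-1)^{n_0}=\omega_\sigma(-1)^2=1$, and the claim for $\kappa$ follows.
\end{proof}

For $\omega=1$ in characteristic zero, the next proposition is part of \cite[Theorem A]{PR}, where it is also deduced from a product formula.

\begin{proposition}\label{prop:kappa}
If $\pi$ is a discrete series with $\omega$-symplectic parameter $\phi$, then $\kappa(\pi)=1$.
\end{proposition}

\begin{proof}
Embed $\pi$ in \eqref{eq:segment}; then $\rho\simeq\rho^*$. If $k$ is even we conclude by Lemma \ref{lm:kappa}(3). If $k$ is odd, then $\phi_\rho$ is $\omega$-symplectic and $\kappa(\pi)=\kappa(\rho)$. So we may assume that $\pi$ is cuspidal. By Corollary \ref{cor:odd} we may assume that $m$ is even, and after an unramified twist that $\omega$ has finite order.

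Write $\JL(\pi)=\St_l(\sigma)$ with $\sigma$ cuspidal on $\GL_{n_0}(F)$. The minimality of $l$ implies that $l$ is prime to $m=ln_0/d$. So $l$ is odd and $\phi_\sigma$ is $\omega$-symplectic. By Lemma \ref{lm:kappa}(1) and \eqref{eq:sign}, $\sigma$ is distinguished for $A=F\times F$ and $\chi=(\omega,1)$.

We globalize $\sigma$ by the Poincar\'e series method of \cite{PSP}. Let $h/n$ be the invariant of $\CM$, with $1\leq h\leq n$. Choose a global field $\fF$ without real places and a set $T$ of $h+1$ places with completion $F$. Choose a separable quadratic field extension $\fE=\fF(u)$ split at $T$, and a finite order Hecke character $\Xi$ of $\fE$ equal to $(\omega,1)$ at each $v\in T$. Put $\Omega=\Xi|_{\A^\times}$, and let $H_0$ be the centralizer of $\fE$ in $G_0=\GL_{n_0}$.

Let $f=\otimes f_v$ be a smooth function on $G_0(\A)$, compactly supported modulo the center and transforming under it by $\Omega^{n_0/2}$. We require each $f_v$ to have nonzero integral against $\Xi_v^{-1}$ over $\fF_v^\times\backslash H_0(\fF_v)$, and to be a matrix coefficient of $\sigma$ if $v\in T$. Such a coefficient exists. Indeed, if $\lambda$ is a nonzero period of $\sigma$, then by Schur orthogonality some function $g\mapsto\lambda(\sigma(g)x)$ pairs nontrivially with a coefficient of $\sigma^\vee$, and one integrates first over $H_0(\fF_v)$. The series $\sum_{\gamma\in\fF^\times\backslash G_0(\fF)}f(\gamma g)$ is cuspidal and $\sigma$-isotypic at each $v\in T$. Its $(H_0,\Xi)$-period is
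\[\sum_{\gamma\in G_0(\fF)/H_0(\fF)}\ \int_{\A^\times\backslash H_0(\A)}f(\gamma y)\,\Xi(y)^{-1}dy.\]
A coset contributes only if the rational matrix $\gamma u\gamma^{-1}$ lies in the compact set $\{gug^{-1}:g\in\operatorname{supp}f\}$. If $f_v$ is supported close enough to the center at one place outside $T$, only the trivial coset contributes, and the period is nonzero. The spectral expansion of the series converges uniformly, and $\A^\times H_0(\fF)\backslash H_0(\A)$ has finite volume. Hence some cuspidal representation $\Sigma$, with $\Sigma_v\simeq\sigma$ for $v\in T$, has a nonzero period. By Propositions \ref{prop:standard} and \ref{prop:pole}, $\Sigma_v\simeq\Sigma_v^*$ at all finite places. By strong multiplicity one this holds at all places.

Let $\fB$ be the division algebra which is $\CM$ at one place $v_0\in T$, has invariant $-1/n$ at the other places of $T$, and is split elsewhere. By \cite{MW89}, the unique irreducible quotient $\Pi'$ of $\Sigma[\frac{l-1}2]\times\dots\times\Sigma[\frac{1-l}2]$ is a discrete automorphic representation. For $v\in T$, the character of $\Pi'_v$ is that of $\pm\St_l(\sigma)$ plus characters induced from Levi subgroups with blocks of sizes $in_0$, $i<l$. These Levi subgroups do not transfer to $\fB_v^\times$, by the minimality of $l$ if $v=v_0$. So $\Pi'=\JL(\Pi)$, where $\Pi_v$ is the discrete series with parameter $\phi$ for each $v\in T$. In particular $\Pi_{v_0}=\pi$.

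We have $\Pi_v\simeq\Pi_v^*$ for all $v$. Moreover $\kappa(\Pi_v)=1$ for $v\neq v_0$, by Corollary \ref{cor:odd} if $v\in T$, and by Lemma \ref{lm:kappa}(1) and (3) otherwise. By multiplicity one, $\Pi$ is stable under $\varphi\mapsto\Omega\bar\varphi$. The symmetric form $\int\varphi\varphi'\Omega^{-1}$ is therefore nonzero on $\Pi$, and $\prod_vc(\Pi_v)=1$. Since $\Omega(-1)=1$, we get $\prod_v\kappa(\Pi_v)=1$, and so $\kappa(\pi)=1$.
\end{proof}

\subsection{Discrete series}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Here $A$ embeds in $\CM$, so $n$ is even. Proposition \ref{prop:pole} gives $r(\pi)\leq1$ and allows us to assume that $\pi\simeq\pi^*$. Put $\phi=\phi_\pi$.

If $\phi$ is $\omega$-symplectic, then by Proposition \ref{prop:kappa} equation \eqref{eq:sign} reads
\[(-1)^{r(\pi)}=-(-1)^m\e_A(\phi).\]
So $r(\pi)=1$ if and only if $\e_A(\phi)=(-1)^m$.

Suppose that $b(\phi)=1$. We must show that $r(\pi)=0$. Let $\pi_0$ be the representation with parameter $\phi$ of the multiplicative group of a division algebra of index $n$. We have $\kappa(\pi_0)=-1$ by Corollary \ref{cor:odd}, so $r(\pi_0)=0$ by Lemma \ref{lm:kappa}(2). Equation \eqref{eq:sign} for $\pi_0$ then gives $\e_A(\phi)=1$. If $\pi$ were distinguished, we would have $\kappa(\pi)=1$, and $m$ would be even by Corollary \ref{cor:odd}. Equation \eqref{eq:sign} for $\pi$ would then read $-1=1$.
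\end{proof}

\subsection{The generic statement}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
(1) If $\pi$ is distinguished, so is its standard module. Proposition \ref{prop:standard} and Theorem \ref{thm:main} give the decomposition. Each $\phi_j\oplus\phi_j^*$ is $\omega$-symplectic, contributes an even integer to $m$, and has $\e_A=1$ by \eqref{eq:conj}. The last assertion follows.

(2) As $\pi$ is an irreducible product, its factors may be reordered. So $\pi$ is the product of the discrete series $\delta_i$ with parameters $\phi_i$, for $i\in I$, and of the representations $\delta_j\times\delta_j^*$, for $j\in J$. The conditions on $\phi_i$ imply that $A$ embeds in the corresponding matrix algebra; for split $A$ this uses Remark \ref{rem:cases}(2). Hence $\delta_i$ is distinguished by Theorem \ref{thm:main}. By Lemma \ref{lm:rational}, $J_{\delta_j}(s)$ has a leading Laurent coefficient at $0$, and it is a nonzero period of $\delta_j\times\delta_j^*$. Finally, a product of distinguished representations is distinguished, because the closed orbit in Lemma \ref{lm:geom} on which $W=W_0$ is free gives a quotient with nonzero coinvariants.
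\end{proof}

\end{document}
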